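\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\N{\mathbb N}
\def\cd{\operatorname{cd}}
\def\Tor{\operatorname{Tor}}
\def\sP{\mathcal P}

\begin{document}

\title{Cohomological dimension of boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all cohomological dimension functions of 2-dimensional
boundaries of torsion-free hyperbolic groups. When the rational
dimension is 2, the primes $p$ with $\dim_{\Z_p}=1$ can form any
recursively enumerable set. In particular, there is a hyperbolic
group of cohomological dimension 3 over $\Q$ and 2 over every field
of positive characteristic, and there is a Markov compactum which is
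$p$-singular for all $p$. For groups with a finite classifying space
of any dimension we determine, up to an additive constant, all the
ways in which the cohomological dimension can depend on the
characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Groups and their boundaries}

Let $\Gamma$ be a torsion-free hyperbolic group and let $\cd_k\Gamma$
denote its cohomological dimension over a ring $k$. The group has a
finite classifying complex. Its boundary $\partial\Gamma$ is a
finite-dimensional compactum, and Pawlik \cite{Pa} proved that it is a
Markov compactum in the sense of Gromov and Dranishnikov \cite{Dr1}.
We use the following results of Bestvina and Mess \cite{BM} (see also
\cite{Be2}, \cite{Dr5}).

\begin{itemize}
\item[(B1)] $\check H^2(\partial\Gamma;\Z)\cong H^3(\Gamma;\Z\Gamma)$
and $\dim\partial\Gamma=\cd_\Z\Gamma-1$. For every field $k$,
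$\dim_k\partial\Gamma=\cd_k\Gamma-1$.
\item[(B2)] Let $U$ be the universal cover of a finite $K(\Gamma,1)$.
Then $\bar U=U\cup\partial\Gamma$ is a contractible compactum in which
$\partial\Gamma$ is a $Z$-set. The translates of any compact subset of
$U$ form a null family in $\bar U$.
\end{itemize}

Thus a compactum with exotic dimensional behavior which occurs as a
boundary gives a group with the same behavior. This paper is about
which behavior occurs.

\subsection{Cohomological dimension}

For a compactum $X$ and an abelian group $B$, the dimension $\dim_BX$
is the largest $n$ such that $H^n_c(O;B)\ne0$ for some open
$O\subset X$. Cohomology of locally compact spaces is \v Cech
cohomology throughout. Let $\sP$ be the set of primes, and write
$\Z_p=\Z/p\Z$. By Bockstein's theorem all these dimensions are
determined by the {\it dimension function} $B\mapsto\dim_BX$ on the
family
$$\sigma=\{\Q\}\cup\{\Z_p,\ \Z_{(p)},\ \Z_{p^\infty}\mid p\in\sP\}.$$
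Dranishnikov's Realization Theorem says that the Bockstein inequalities
are the only restrictions on this function for arbitrary compacta
\cite{Dr4}. A compactum is {\it $p$-singular} if the four dimensions
attached to $\Q$ and $p$ are not all equal.

For Markov compacta Dranishnikov \cite{Dr1} proved that
$\dim_{\Z_{(p)}}X=\dim_\Q X$ for almost all $p$. He built examples
with low rational dimension and examples with low mod $p$ dimension,
and he suggested that a Markov compactum is $p$-singular for only
finitely many $p$.

Groups with low rational dimension are known. Bestvina and Mess
\cite{BM} found a hyperbolic group with $\cd_\Q=2$ and $\cd_\Z=3$, and
further examples are in \cite{Be1}, \cite{Dr2}, \cite{DL}. All of them
come from Coxeter groups. There the dimension is read off from the
homology of finitely many finite complexes. This forces
$\cd_\Q\le\cd_{\Z_p}$ for all $p$, with equality for almost all $p$.
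We know of no earlier example of a group with $\cd_{\Z_p}<\cd_\Q$.

\subsection{Results}

Our first theorem is the Realization Theorem for 2-dimensional
boundaries. We write r.e.\ for recursively enumerable.

\begin{Thm}\label{main1}
Let $\beta:\sigma\to\{1,2\}$ be a function which is not identically
$1$. It is the dimension function of the boundary of a torsion-free
hyperbolic group if and only if one of the following holds.
\begin{itemize}
\item[(i)] $\beta(\Q)=\beta(\Z_{p^\infty})=1$ and
$\beta(\Z_p)=\beta(\Z_{(p)})$ for all $p$, and $\beta(\Z_p)=2$ for
only finitely many $p$.
\item[(ii)] $\beta(\Q)=\beta(\Z_{(p)})=2$ for all $p$, the sets
$$S=\{p\mid\beta(\Z_p)=1\},\qquad T=\{p\mid\beta(\Z_{p^\infty})=1\}$$
are r.e., and $S\subset T$.
\end{itemize}
\end{Thm}

Case (i) is the type of the known examples. The inclusion $S\subset T$
in case (ii) is a Bockstein inequality. So when the rational dimension
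is 2, computability is the only thing that separates the dimension
functions of these boundaries from those of arbitrary 2-dimensional
compacta. Taking $S=T=\sP$ and using (B1) and \cite{Pa}, we obtain the
following.

\begin{Cor}\label{cor}
There is a torsion-free hyperbolic group $\Gamma$ such that
$\cd_\Q\Gamma=3$ and $\cd_k\Gamma=2$ for every field $k$ of positive
characteristic. Its boundary is a Markov compactum which is
$p$-singular for every prime $p$.
\end{Cor}

This disproves the suggestion from \cite{Dr1} recalled above. The
second theorem treats all dimensions. A group is of {\it type F} if it
has a finite classifying complex.

\begin{Thm}\label{main2}
For a function $\delta:\{0\}\cup\sP\to\{0,1,2,\dots\}$ the following
are equivalent.
\begin{itemize}
\item[(a)] There are a group $\Gamma$ of type F and an integer $s$
such that $\cd_k\Gamma=\delta(\operatorname{char}k)+s$ for every field
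$k$.
\item[(b)] $\delta(p)\le\delta(0)$ for almost all $p$, and the set
$\{p\mid\delta(p)\le m\}$ is r.e.\ for every $m$.
\end{itemize}
If (b) holds and
$\delta(0)\ge2(\max\delta-\delta(0))+3(\delta(0)-\min\delta)$, then
one can take $s=0$.
\end{Thm}

\subsection{The construction}

Our groups are defined by one building block. The block is an infinite
2-complex $L$ with a free cocompact action of a hyperbolic group. The
module $H^2_c(L)$ can be prescribed, and it controls the dimension of
the boundary. Unlike the cohomology of a finite nerve, this module can
be a rational vector space.

The tools are classical: Davis's reflection group trick \cite{Da},
Dranishnikov's flag-no-square subdivision \cite{Dr3}, the Rips
construction \cite{Ri}, and Higman's embedding theorem \cite{Hi}.
Related ways of combining reflections or cones with hyperbolization
appear in \cite{Bel} and \cite{AOS}. The passage from rings to modules
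in Lemma~\ref{bimodule} is a linear form of Mihailova's fibre product
\cite{Mi}.

\subsection{Open problems}

Two things are not proved here. First, the groups in
Theorem~\ref{main2} are products of hyperbolic groups, and we do not
know whether they can be made hyperbolic. Second, we do not determine
the least shift $s$. In particular we do not obtain the full
group-theoretic versions of the examples in \cite{Dr1}.

Question: {\it Are there hyperbolic groups of arbitrarily large
dimension with $\cd_\Q=2$, or with $\cd_{\Z_p}=2$?}

\section{Cohomological dimension and the top cohomology}

\subsection{Dimension of a 2-dimensional boundary}

For principal ideal domains the next lemma is a case of the
Bestvina--Mess formula \cite{BM}, \cite{Dr5}. We also need it for
$\Z_{p^\infty}$, so we give a proof.

\begin{Lem}\label{top}
Let $\Gamma$ be a torsion-free hyperbolic group with a finite
3-dimensional $K(\Gamma,1)$, and let $D=H^3(\Gamma;\Z\Gamma)$ be
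nonzero. For every abelian group $B\ne0$,
$$\dim_B\partial\Gamma=2\ \text{ if }\ D\otimes B\ne0,\qquad
\dim_B\partial\Gamma=1\ \text{ if }\ D\otimes B=0.$$
\end{Lem}

\begin{proof}
Put $X=\partial\Gamma$. By (B1), $\dim X=2$. Hence $1\le\dim_BX\le2$,
and $H^2_c(O;B)=H^2_c(O;\Z)\otimes B$ for every open $O\subset X$.
For $O=X$ this group is $D\otimes B$, which proves the first claim.

Assume that $D\otimes B=0$, and let $O\subset X$ be open. We show that
$H^2_c(O;B)=0$. Let $U$ be the universal cover of the given complex.
Then $H^3_c(U;B)=D\otimes B=0$. Choose an open $O'\subset\bar U$ with
$O'\cap X=O$.

Let $\xi\in O$. Since $X$ is a $Z$-set, $\bar U\setminus\{\xi\}$ is
contractible. So there is an open neighborhood $V\subset O'$ of $\xi$
such that the compact set $\bar U\setminus O'$ is null-homotopic in
$\bar U\setminus V$. As $\bar U$ is contractible, we have
$H^2_c(V;B)=\check H^1(\bar U\setminus V;B)$, and likewise for $O'$.
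Therefore
\begin{equation}\label{zero}
H^2_c(V;B)\to H^2_c(O';B)\quad\text{is the zero map.}
\end{equation}
Let $O_1$ be an open neighborhood of $\xi$ in $X$ whose closure lies
in $V$. Since $H^3_c$ vanishes on open subsets of $X$, the
Mayer--Vietoris sequence shows that $H^2_c(O;B)$ is generated by the
images of the groups $H^2_c(O_1;B)$ as $\xi$ varies. Thus it suffices
to show that $x\otimes b$ dies in $H^2_c(O;B)$ for all
$x\in H^2_c(O_1;\Z)$ and $b\in B$.

For a 3-cell $e$ of $U$ the class $[e]\otimes b$ vanishes in
$H^3_c(U;B)$. So it vanishes in $H^3_c(N(e);B)$ for some relatively
compact open set $N(e)\supset\bar e$ of $U$. We choose these sets
equivariantly. By (B2) they form a null family. Hence there is an open
$V_1\subset V$ with $V_1\cap X=O_1$ such that $N(e)\subset V$ whenever
$e$ meets $V_1$.

The connecting homomorphism takes $x$ to a class
$x'\in H^3_c(V_1\cap U;\Z)$. This class is a finite sum of classes of
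small open balls in 3-cells that meet $V_1$. By the choice of $V_1$,
the class $x'\otimes b$ dies in $H^3_c(V\cap U;B)$. The sequence
$$H^2_c(V;B)\to H^2_c(V\cap X;B)\to H^3_c(V\cap U;B)$$
is exact, so the image of $x\otimes b$ in the middle group comes from
$H^2_c(V;B)$. By \eqref{zero} it dies in $H^2_c(O;B)$.
\end{proof}

We note that for an abelian group $D$
\begin{equation}\label{prufer}
D\otimes\Z_{p^\infty}=0\iff D/\Tor D\ \text{ is $p$-divisible.}
\end{equation}
Indeed, the tensor product equals $D'[1/p]/D'$, where $D'=D/\Tor D$.

\subsection{Restrictions on cohomological dimensions}

\begin{Prop}\label{restr1}
Let $\Gamma$ be a torsion-free hyperbolic group with
$\dim\partial\Gamma=2$. Then the dimension function of
$\partial\Gamma$ satisfies (i) or (ii) of Theorem~\ref{main1}.
\end{Prop}

\begin{proof}
By (B1), $\cd_\Z\Gamma=3$. So $\Gamma$ has a finite 3-dimensional
$K(\Gamma,1)$ \cite[VIII.7.1]{Br}, and $D=H^3(\Gamma;\Z\Gamma)$ is a
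nonzero finitely presented $\Z\Gamma$-module. Let $d_1,\dots,d_n$ be
its generators. We apply Lemma~\ref{top}.

If $D\otimes\Q=0$, then one positive integer kills all the $d_i$, and
hence kills $D$. So $D\otimes\Z_{p^\infty}=0$ for all $p$. Each of
$D\otimes\Z_p$ and $D\otimes\Z_{(p)}$ is nonzero exactly when $D$ has
$p$-torsion, which happens for finitely many $p$. This is (i).

If $D\otimes\Q\ne0$, then $D\otimes\Z_{(p)}\ne0$ for all $p$. We have
$p\in S$ if and only if there are $d_i'\in D$ with $d_i=pd_i'$ for all
$i$. By \eqref{prufer}, $p\in T$ if and only if there are $d_i'\in D$
and $m\ge1$ with $md_i=mpd_i'$ for all $i$. Thus $S\subset T$. The
valid equalities in a finitely presented module over the group ring of
a finitely presented group can be enumerated. So $S$ and $T$ are r.e.
\end{proof}

\begin{Prop}\label{restr2}
Let $\Gamma$ be of type F. Then $\cd_{\Z_p}\Gamma\le\cd_\Q\Gamma$ for
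almost all $p$, and the set $\{p\mid\cd_{\Z_p}\Gamma\le m\}$ is r.e.\
for every $m$.
\end{Prop}

\begin{proof}
Let $C_*$ be a finite free resolution of $\Z$ over $\Z\Gamma$, and let
$\partial$ be the matrix of $C_{m+1}\to C_m$. For a field $k$ we have
$\cd_k\Gamma\le m$ if and only if the cokernel of $\partial\otimes k$
is projective. This holds if and only if there is a matrix $Y$ over
$k\Gamma$ with $\partial Y\partial=\partial$.

A solution over $\Q\Gamma$ has finitely many denominators, so it
reduces modulo almost every prime. The valid equalities in
$\Z_p\Gamma$ can be enumerated uniformly in $p$, since $\Gamma$ is
finitely presented. So the primes for which a solution exists form an
r.e.\ set.
\end{proof}

\section{Hyperbolic groups defined by one building block}

In this section we prove the following.

\begin{Thm}\label{module}
Let $R$ be a finitely presented group and let $M$ be a finitely
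presented right $\Z R$-module. Then there is a torsion-free hyperbolic
group $\Gamma$ with a finite 3-dimensional $K(\Gamma,1)$ such that for
every abelian group $B$
$$H^3(\Gamma;\Z\Gamma)\otimes B=0\iff M\otimes B=0.$$
\end{Thm}

\subsection{The building block}

By the Rips construction \cite{Ri} there is an exact sequence
$1\to N\to Q\to R\to1$ with the following properties. The group $N$ is
finitely generated, and $Q$ has a finite $C'(1/6)$ presentation
without proper powers. Thus $Q$ is torsion-free and hyperbolic, and
the universal cover $E$ of its presentation 2-complex is contractible.

The module $M$ is finitely presented over $\Z Q$. To see this, lift a
presentation over $\Z R$ and add the relations $y\nu=y$, where $y$
runs over the generators of $M$ and $\nu$ over the generators of $N$.

A simplicial complex is {\it flag-no-square} if it is flag and every
4-cycle in it has a diagonal. Every 2-dimensional simplicial complex
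has a canonical flag-no-square subdivision, in which each edge is
halved and each triangle is cut into ten triangles \cite{Dr3},
\cite{PS}.

\begin{Lem}\label{block}
There is a 2-dimensional flag-no-square complex $L$ with a free
$Q$-action such that
\begin{itemize}
\item[(1)] $L/Q$ is a finite simplicial complex;
\item[(2)] there is an equivariant map $f:L\to E^{(1)}$ to the
1-skeleton of $E$;
\item[(3)] $H^2_c(L;\Z)\cong M$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $M$ have generators $y_i$ and relations $\sum_iy_ic_{ij}=0$ over
$\Z Q$, where $c_{ij}=\sum_gc_{ij}(g)g$. Let $x_1,\dots,x_n$ be the
generators of $Q$, and choose a word $w_g$ in them for each $g\in Q$.
Let $K_0$ be the presentation 2-complex with generators $x_l$ and
$e_j$ and with relators
$$r_i=\prod_j\prod_g w_g\,e_j^{c_{ij}(g)}\,w_g^{-1}.$$
The factors are taken in any order. When the $e_j$ are deleted, each
$r_i$ becomes freely trivial. So collapsing the loops $e_j$ extends to
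a map from $K_0$ to the wedge of circles $E^{(1)}/Q$. It induces an
epimorphism $\pi_1K_0\to Q$.

In $\Z Q$ the Fox derivatives of the relators are
$\partial r_i/\partial e_j=c_{ij}$ and $\partial r_i/\partial x_l=0$.
Hence $H^2(K_0;\Z Q)\cong M$. Replace $K_0$ by a homotopy equivalent
finite simplicial 2-complex $K$. Let $L$ be the canonical subdivision
of the $Q$-cover of $K$. Then (1) and (2) hold, and
$H^2_c(L;\Z)=H^2(K;\Z Q)\cong M$.
\end{proof}

\subsection{The group}

Let $\Sigma$ be the vertex set of $L$, and let $W$ be the right-angled
Coxeter group with nerve $L$. For $A\subset\Sigma$, the subgroup $W_A$
generated by $A$ is the Coxeter group of the full subcomplex on $A$.
Every finite subgroup of $W$ is conjugate into $W_A$ for a simplex $A$
\cite{Da}. Hence it is elementary abelian of order at most 8.

The group $Q$ acts on $W$ by permuting $\Sigma$. We set
$$G=W\rtimes Q.$$
Let $\Gamma$ be the kernel of the homomorphism $G\to(\Z_2)^{\Sigma/Q}$
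which kills $Q$ and takes each $s\in\Sigma$ to the basis element given
by its orbit. Finite subgroups of $G$ lie in $W$, since $Q$ is
torsion-free. By Lemma~\ref{block}(1) the vertices of a simplex lie in
distinct orbits. Therefore $\Gamma$ is a torsion-free subgroup of
finite index in $G$.

\begin{Lem}\label{hyp}
The groups $G$ and $\Gamma$ are hyperbolic.
\end{Lem}

\begin{proof}
The group $G$ acts on the Cayley graph $C$ of $(W,\Sigma)$. The action
is transitive on vertices, with stabilizer $Q$. There are finitely
many orbits of edges, and edge stabilizers have order 2. We show that
$C$ is hyperbolic and {\it fine}, that is, each edge lies in only
finitely many circuits of any given length. Then $G$ is hyperbolic
relative to $Q$ in the sense of Bowditch \cite[Definition 2]{Bo}. A
finitely generated group which is hyperbolic relative to a hyperbolic
subgroup is hyperbolic \cite{Os}.

{\it Fineness.} Consider a circuit of length $n$ through the edge
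$\{1,s\}$, and let $A$ be the set of its labels. A circuit in the
Cayley graph of a free product lies in a coset of one factor. Hence
the full subcomplex on $A$ is connected. So $A$ lies in the $n$-ball
about $s$ in $L$, which is finite.

{\it Hyperbolicity.} The distance in $C$ is the number of separating
walls. Take four vertices. They can be split into two pairs in three
ways. Let $n_1\ge n_2\ge n_3$ be the numbers of walls realizing these
splittings, and let $n_0$ be the number of walls which separate one
vertex from the other three. The three sums of opposite distances are
$n_0+2n_i+2n_j$ for $1\le i<j\le3$. The two largest sums differ by at
most $2n_2$. So the four-point condition follows if $n_2\le7$.

Two walls realizing different splittings have all four quadrants
nonempty. Hence their reflections generate a finite group, and so they
commute. Suppose that $n_2\ge8$. Among any eight distinct reflections
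there are two which do not commute, because finite subgroups have
order at most 8. These two generate an infinite dihedral group. We
thus find two commuting infinite dihedral subgroups, and hence a copy
of $\Z^2$ in $W_A$ for some finite $A$. But the full subcomplex on $A$
is flag-no-square, so $W_A$ is hyperbolic by Moussong's theorem
\cite{Da}. This is a contradiction.
\end{proof}

\subsection{The top cohomology}

Let $L'$ be the barycentric subdivision of $L$. After an equivariant
homotopy in $E^{(1)}$ we may assume that $f:L'\to E^{(1)}$ is
cellular. Let $Y\supset L'$ be the mapping cylinder of $f$, viewed as
a map to $E$. It is a contractible 3-complex with a free cocompact
$Q$-action. For $s\in\Sigma$ let $Y_s$ be the closed star of $s$ in
$L'$. We form Davis's complex
$$U=(W\times Y)/\sim,$$
where $(w,y)\sim(ws,y)$ for $y\in Y_s$. The group $G$ acts on $U$
properly and cocompactly by $(w,q)[w',y]=[w\,q(w'),qy]$.

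Since $Y$ is contractible, it is homotopy equivalent rel $L'$ to the
cone over $L'$. Hence $U$ is homotopy equivalent to the usual Davis
complex of $W$. The latter is an increasing union of the Davis
complexes of the groups $W_A$ with $A$ finite, which are contractible
\cite{Da}. So $U/\Gamma$ is a finite 3-dimensional $K(\Gamma,1)$, and
$H^3(\Gamma;\Z\Gamma)=H^3_c(U;\Z)$.

\begin{Lem}\label{epi}
There are epimorphisms of abelian groups
$$\bigoplus_{w\in W}M\to H^3_c(U;\Z)\to M.$$
\end{Lem}

\begin{proof}
The 3-cells of $U$ are the cells $w(e\times(0,1))$, where $w\in W$ and
$e$ is an oriented 2-simplex of $L'$. The group $H^3_c(U;\Z)$ is
generated by their classes $[e]_w$, with one relation for each 2-cell.
There are three kinds of 2-cells.
\begin{itemize}
\item For fixed $w$, the cells $w(a\times(0,1))$, with $a$ an edge of
$L'$, give the defining relations of $H^2_c(L';\Z)\cong M$ among the
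$[e]_w$.
\item A 2-simplex $e$ of $L'$ lies in exactly one star $Y_s$. The cell
$we=wse$ gives the relation $[e]_w+[e]_{ws}=0$.
\item Translates of the 2-cells of $E$ give no relations, since
$f(L')\subset E^{(1)}$.
\end{itemize}
This gives the first epimorphism. The second is
$[e]_w\mapsto(-1)^{\ell(w)}[e]$, where $\ell$ is the word length in
$W$. It respects all the relations.
\end{proof}

\noindent PROOF OF THEOREM~\ref{module}. The group $\Gamma$ is
hyperbolic by Lemma~\ref{hyp}. The epimorphisms of Lemma~\ref{epi}
remain epimorphisms after tensoring with $B$.\qed

\begin{Ex}
The construction works for any torsion-free hyperbolic group $Q$ with
a finite aspherical presentation. Take $Q=\Z$, and let $L$ be a
subdivision of the bi-infinite mapping telescope of a map $S^1\to S^1$
of degree $p$. Then $M=\Z[1/p]$. The resulting group has
$\cd_{\Z_p}=2$ and $\cd_\Q=3$. A larger $Q$ is used below in order to
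invert infinitely many primes.
\end{Ex}

\section{Boundaries with low mod $p$ dimension}

\subsection{From rings to modules}

Rings are associative and have a unit. A ring is {\it finitely
presented} if it is a quotient of a free ring
$\Z\langle X_1,\dots,X_n\rangle$ by a finitely generated two-sided
ideal.

\begin{Lem}\label{bimodule}
Let $A$ be a finitely presented ring. There are a finitely generated
free group $F$ and a finitely presented $\Z[F\times F]$-module which
is isomorphic to $A^4$ as an abelian group.
\end{Lem}

\begin{proof}
The matrix ring $M_2(A)$ is finitely presented. It is generated by the
invertible matrices
$$\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\begin{pmatrix}1&a\\0&1\end{pmatrix},$$
where $a$ is $1$ or one of the generators of $A$. So there is a ring
epimorphism $\phi:\Z F\to M_2(A)$ with $F$ free of finite rank. Its
kernel is generated as a two-sided ideal by finitely many elements
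$\rho_j$.

Let $F\times F$ act on $\Z F$ and on $M_2(A)$ by
$\xi\cdot(g,g')=g^{-1}\xi g'$. The module $\Z F$ is generated by $1$,
with defining relations $1\cdot(g,g)=1$ for $g$ in a basis of $F$. Its
submodules are the two-sided ideals. Adding the relations $\rho_j=0$
gives a finite presentation of the module $M_2(A)$.
\end{proof}

\subsection{Rings with prescribed invertible primes}

\begin{Lem}\label{higman}
Let $S\subset\sP$ be r.e. There are a finitely presented group $\Pi$,
a finitely generated subgroup $H\subset\Pi$, and elements
$\alpha,\tau\in\Pi$ such that
\begin{itemize}
\item[(1)] all orbits of $\tau$ on the set $H\backslash\Pi$ of right
cosets are infinite;
\item[(2)] for $m,n\in\Z$, we have $\tau^{-n}\alpha\tau^m\in H$ if and
only if $m=n\in S$.
\end{itemize}
\end{Lem}

\begin{proof}
The group
$$\langle a,t,b\mid[b,t^{-n}at^n]=1,\ n\in S\rangle$$
is an HNN extension of the free group on $a,t$. The elements
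$t^{-n}at^n$, $n\in\Z$, freely generate a free group. By Britton's
lemma, $b$ commutes with $t^{-n}at^n$ if and only if $n\in S$.

Higman's theorem \cite{Hi} says that a finitely generated group with
an r.e.\ set of defining relations embeds in a finitely presented
group. Let $\Pi_0$ be such a group for the presentation above. Put
$$\Pi=\Pi_0\times\Pi_0\times\Z,\qquad
H=\{(g,b^{-1}gb,0)\mid g\in\Pi_0\},$$
and take $\alpha=(a,a,0)$ and $\tau=(t,t,1)$. The last coordinate
gives (1), and it forces $m=n$ in (2). Finally, $(g,g,0)\in H$ if and
only if $g$ commutes with $b$.
\end{proof}

Let $A_S$ be the ring obtained from $\Z\Pi$ by adjoining noncommuting
generators $e,e',h,v,y$ subject to the relations
\begin{gather}
e\gamma=e,\qquad ee'=1,\label{r1}\\
eh=0,\qquad\tau^{-1}h=(h+1)\tau^{-1},\label{r2}\\
hv+(\alpha-1)y=1.\label{r3}
\end{gather}
Here $\gamma$ runs over a finite generating set of $H$. Let $A'_S$ be
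obtained from $A_S$ by adjoining one more generator $v'$ and the
relation
\begin{equation}\label{r4}
h=h^2v'.
\end{equation}
Both rings are finitely presented.

\begin{Lem}\label{invert}
Every $p\in S$ is invertible in $A_S$ and in $A'_S$. For every prime
$p$ we have $p\in p^2A'_S$.
\end{Lem}

\begin{proof}
By \eqref{r2}, $e\tau^{-p}h=p\,e\tau^{-p}$. If $p\in S$, then
$\tau^{-p}\alpha\tau^p\in H$, so $e\tau^{-p}(\alpha-1)=0$ by
\eqref{r1}. Multiply \eqref{r3} by $e\tau^{-p}$ on the left and by
$\tau^pe'$ on the right. We get $p\,e\tau^{-p}v\tau^pe'=1$. The same
operation applied to \eqref{r4} gives
$p=p^2e\tau^{-p}v'\tau^pe'$ for every $p$.
\end{proof}

\begin{Lem}\label{model}
Let $\Lambda$ be one of the local rings $\Q(z)$, $\Z_p(z)$,
$\Z[z]_{(p)}$, where $z$ is a variable and $p\notin S$. Then $A_S$
acts on a nonzero free $\Lambda$-module. If $\Lambda$ is a field, then
so does $A'_S$.
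\end{Lem}

\begin{proof}
Put $\Omega=H\backslash\Pi$. By Lemma~\ref{higman}(1) there is a
function $\eta:\Omega\to\Lambda$ with
$\eta(\omega\tau^{-1})=\eta(\omega)+1$, such that $\eta(H)=0$ and
$\eta$ takes the value $z$ on every other $\tau$-orbit. Let $\Omega_0$
be the set of points where $\eta$ is not a unit.

All the elements $z+n$ are units. So $\Omega_0$ consists of the cosets
$H\tau^{-n}$ for which $n$ vanishes in the residue field of $\Lambda$.
No such $n$ belongs to $S$. Hence Lemma~\ref{higman}(2) gives
\begin{equation}\label{disj}
\Omega_0\alpha\cap\Omega_0=\emptyset.
\end{equation}
Define operators, acting on the right, on the free $\Lambda$-module
with basis $\Omega$. Put $\omega h=\eta(\omega)\omega$ and
$$\begin{array}{lll}
\omega y=-\omega,&\omega v=0&\text{for }\omega\in\Omega_0,\\[2pt]
\omega y=0,&\omega v=\eta(\omega)^{-1}(\omega-\omega\alpha y)
&\text{for }\omega\notin\Omega_0.
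\end{array}$$
The second relation in \eqref{r2} holds by the choice of $\eta$.
Relation \eqref{r3} holds on $\Omega_0$ by \eqref{disj}, and it holds
off $\Omega_0$ by the definition of $v$. If $\Lambda$ is a field, put
$\omega v'=0$ on $\Omega_0$ and $\omega v'=\eta(\omega)^{-1}\omega$
elsewhere. Then \eqref{r4} holds.

Now take the direct sum of countably many copies of this module. It
has the countable basis $\Omega\times\N$. Let $e$ map this basis
bijectively onto $\{H\}\times\N$. Let $e'$ be the inverse of this
bijection on $\{H\}\times\N$, and zero on the other basis elements.
Then \eqref{r1} and the relation $eh=0$ hold as well.
\end{proof}

\begin{Prop}\label{ring}
Let $S\subset T\subset\sP$ be r.e. Then $A=A_T\times A'_S$ is a
finitely presented ring such that $A\otimes\Q\ne0$ and
$$A\otimes\Z_p=0\iff p\in S,\qquad
A\otimes\Z_{p^\infty}=0\iff p\in T.$$
\end{Prop}

\begin{proof}
A product of two finitely presented rings is finitely presented.
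Lemma~\ref{model} with $\Lambda=\Q(z)$ shows that $A\otim\Q\ne0$.

If $p\in S$, then $p$ is invertible in both factors by
Lemma~\ref{invert}. If $p\notin S$, then $A'_S$ acts on a nonzero
vector space over $\Z_p(z)$, so $A\otimes\Z_p\ne0$.

By \eqref{prufer}, $A\otimes\Z_{p^\infty}=0$ if and only if
$m\in mpA$ for some integer $m\ge1$. If $p\in T$, this holds with
$m=p$ by Lemma~\ref{invert}. Let $p\notin T$, and suppose that
$m=mpu$ with $u\in A_T$. Consider the free $\Z[z]_{(p)}$-module from
Lemma~\ref{model}. Each of its elements $\xi$ satisfies
$\xi=p\,\xi u$. This is impossible for a basis element.
\end{proof}

\noindent PROOF OF THEOREM~\ref{main1}. Suppose that $\beta$ is the
dimension function of $\partial\Gamma$. Since $\partial\Gamma$ is
finite-dimensional, the theorems of Alexandroff and Bockstein
\cite{Dr4} give $\dim\partial\Gamma=2$. So the conditions are
necessary by Proposition~\ref{restr1}.

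Conversely, let $\beta$ be given. In case (i), let $m>1$ be the
product of the primes with $\beta(\Z_p)=2$. Take $M=\Z/m\Z$, as a
module over the trivial group. In case (ii), let $M$ be the module
which Lemma~\ref{bimodule} assigns to the ring of
Proposition~\ref{ring}. In both cases, for all $B\in\sigma$, we have
$M\otimes B\ne0$ if and only if $\beta(B)=2$. Let $\Gamma$ be the
group given by Theorem~\ref{module}. By Lemma~\ref{top},
$\dim_B\partial\Gamma=\beta(B)$ for all $B\in\sigma$.\qed

\section{Groups of higher dimension}

Let $\Gamma$ be of type F and let $k$ be a field. Then $\cd_k\Gamma$
is the largest $i$ with $H^i(\Gamma;k\Gamma)\ne0$ \cite[VIII.6]{Br}.
Therefore it depends only on the characteristic of $k$. By the
K\"unneth formula,
\begin{equation}\label{prod}
\cd_k(\Gamma\times\Gamma')=\cd_k\Gamma+\cd_k\Gamma'
\end{equation}
for groups of type F.

\medskip
\noindent PROOF OF THEOREM~\ref{main2}. Proposition~\ref{restr2} shows
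that (a) implies (b).

Assume (b). Then $\delta$ is bounded. Put $a=\max\delta-\delta(0)$ and
$b=\delta(0)-\min\delta$, and consider the nonempty sets of primes
\begin{align*}
P_i&=\{p\mid\delta(p)\ge\delta(0)+i\},&&1\le i\le a,\\
S_j&=\{p\mid\delta(p)\le\delta(0)-j\},&&1\le j\le b.
\end{align*}
The sets $P_i$ are finite and the sets $S_j$ are r.e.

By Theorem~\ref{main1}(i) and (B1), there is a torsion-free hyperbolic
group $\Gamma_i^+$ of dimension 3 over $\Z_p$ for $p\in P_i$, and of
dimension 2 over all other prime fields. By Theorem~\ref{main1}(ii)
with $S=T=S_j$, there is a torsion-free hyperbolic group $\Gamma_j^-$
of dimension 2 over $\Z_p$ for $p\in S_j$, and of dimension 3 over all
other prime fields. For $r\ge0$ put
$$\Gamma=\prod_{i=1}^a\Gamma_i^+\times\prod_{j=1}^b\Gamma_j^-\times\Z^r.$$
This group is of type F. By \eqref{prod}, $\cd_\Q\Gamma=2a+3b+r$ and
$$\cd_{\Z_p}\Gamma-\cd_\Q\Gamma
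=\#\{i\mid p\in P_i\}-\#\{j\mid p\in S_j\}=\delta(p)-\delta(0).$$
So (a) holds with $s=2a+3b+r-\delta(0)$. If $\delta(0)\ge2a+3b$, we
can choose $r$ so that $s=0$.\qed

\end{document}
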